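\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H^2}
\newcommand{\eps}{\varepsilon}

\title[Minimal surfaces without ellipticity]{Regularity of anisotropic minimal surfaces\\ in $\R^3$ without ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in $\R^3$ minimizers and almost minimizers of surface energies
$$\int_{\partial E}\Phi(x,\nu)\,d\HH$$
are locally Lipschitz graphs, with no singular set, whenever $\Phi$ is convex and $C^{1,1}$ in $\nu$ and H\"older continuous in $x$. No ellipticity is assumed. The Cahn--Hoffman field is continuous, and the surfaces are $C^1$ if $\Phi$ is strictly convex. We also classify the global minimizers.
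\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the regularity of sets $E\subset\R^3$ that minimize an anisotropic surface energy
\begin{equation}\label{energy}
\int_{\partial E}\Phi(x,\nu)\,d\HH,
\end{equation}
where $\nu$ is the unit normal. Such energies describe crystal interfaces \cite{T} and area in Finsler manifolds. If $\Phi$ is elliptic, that is, smooth and uniformly convex in the directions tangent to the sphere, a theorem of Almgren, Schoen and Simon \cite{SSA} states that minimizers in $\R^3$ have no singular points. Figalli \cite{F} lowered the smoothness to $C^{1,1}$, keeping the uniform convexity. See \cite{B} for almost minimizers and \cite{DR} for a recent account. The theorem fails in $\R^4$, by an example of Morgan \cite{Mo}.

Ellipticity is lost for integrands as simple as the $\ell^4$ norm, and for the convex envelope of any nonconvex surface tension. For such integrands Ambrosio, Novaga and Paolini \cite{ANP} developed the regularity theory in the plane. In $\R^3$ there are density estimates, results for energies with a special structure \cite{NP}, and singular examples for nonsmooth integrands \cite{TC}. To our knowledge it was open whether the boundary of a minimizer must be a topological surface, even for the $\ell^4$ norm.

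More is known for degenerate integrals $\int F(\nabla u)$ in two variables. There are $C^1$ results under conditions on the degeneracy set \cite{DS,LL}, continuity results for $\nabla F(\nabla u)$ \cite{SaV,CF}, and a partial regularity theorem for strictly monotone equations \cite{LT}. These works start from a Lipschitz graph, and in the parametric problem that is the property to be proved.

We show that in $\R^3$ ellipticity can be dropped entirely. If $\Phi=\Phi(x,p)$ is convex in $p$, H\"older continuous in $x$, and satisfies the upper bound
$$D^2_p\Phi\le C\qquad\text{on the unit sphere},$$
then the boundary of an almost minimizer is a Lipschitz graph near each of its points, and the vector $\Phi_p(x,\nu)$ is continuous on it (Theorem \ref{main}). If $\Phi$ is strictly convex, with no modulus prescribed, the boundary is $C^1$.

The classical proof combines the stability inequality with a comparison between flat minimizers and solutions of the linearized equation. Neither tool is available here, since the surface is not known to be smooth and the linearized operator may vanish identically. We rely instead on an idea of Savin and Valdinoci \cite{SV}. To prove monotonicity of global minimizers with quadratic energy growth, they replace the second variation by a comparison with translated copies of the minimizer. The copies are glued to the original by a logarithmic cutoff and recombined by taking maxima and minima. The cost of the gluing involves only an upper bound on the Hessian of the integrand, and minimal surfaces in $\R^3$ have exactly quadratic growth. A local, quantitative form of this method was developed for nonlocal perimeters in \cite{CSV}.

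In \cite{SV} the gain that offsets this cost comes from uniform convexity, and the minimizer is assumed to be at least Lipschitz. We obtain a gain with neither assumption. First we average all the translates of size less than $t$, and use the coarea formula in place of maxima and minima. The energy saved by averaging controls the oscillation of $\Phi_p(\nu)$ at scale $t$. Next we find a cylinder along whose lateral boundary $\Phi_p(\nu)$ is almost constant at all relevant scales, so that $E$ is almost monotone there. Finally we rearrange $E$ into an epigraph inside the cylinder. This saves energy unless $\Phi_p(\nu)$ is almost constant inside as well. The last two steps are a parametric version of the planar argument by good circles and the maximum principle, as used in \cite{DS}. The rearrangement is the classical one for minimal graphs, see \cite[Chapter 14]{G}.

The theorems are stated in Section \ref{s2}, and Section \ref{s3} contains applications. Section \ref{s4} is devoted to the local analysis and Section \ref{s5} to the comparison with translations. We combine them in Section \ref{s6}. Section \ref{s7} gives two examples, and Section \ref{s8} proves the remarks used along the way.

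\section{Main results}\label{s2}

Let $\Omega\subset\R^3$ be open and $\Phi:\Omega\times\R^3\to[0,\infty)$. We assume that $\Phi(x,\cdot)$ is convex, positively homogeneous of degree one, and differentiable away from the origin. It need not be even. For some $M\ge1$ and $\beta\in(0,1]$ we require
\begin{equation}\label{H1}
M^{-1}|p|\le\Phi(x,p)\le M|p|,\qquad |\Phi(x,p)-\Phi(y,p)|\le M|x-y|^\beta|p|,
\end{equation}
and
\begin{equation}\label{H2}
\Phi(x,p+w)\le\Phi(x,p)+\Phi_p(x,p)\cdot w+M|w|^2\qquad\text{for }|p|=1,\ w\in\R^3 .
\end{equation}
Since $|\Phi_p|\le M$, condition \eqref{H2} holds with a larger $M$ as soon as the functions $\Phi(x,\cdot)$ are uniformly $C^{1,1}$ on the unit sphere.

For a set $E$ of locally finite perimeter in $\Omega$ we write $D\chi_E=\nu\,\sigma$. Here $\sigma$ is the area measure of the reduced boundary and $\nu$ is the \emph{inner} normal. To work with the outer normal, replace $\Phi(x,p)$ by $\Phi(x,-p)$. We set
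$$\Sigma:=\operatorname{spt}\sigma,\qquad P(E;A):=\int_A\Phi(x,\nu)\,d\sigma .$$
We refer to \cite{Ma} for the standard facts on sets of finite perimeter.

\begin{definition}\label{almost}
The set $E$ is an \emph{almost minimizer} in $\Omega$ if, for some $\Lambda\ge0$,
$$P(E;B_r(x))\le P(F;B_r(x))+\Lambda r^{2+\beta}$$
whenever $E\triangle F\Subset B_r(x)\Subset\Omega$. It is a \emph{minimizer} if $\Lambda=0$.
\end{definition}

\begin{definition}
The \emph{Cahn--Hoffman field} of $E$ (see \cite{HC}) is
$$\xi(x):=\Phi_p(x,\nu(x)),$$
defined for $\sigma$-almost every $x$.
\end{definition}

\begin{remark}\label{rdens}
Almost minimizers satisfy the usual density estimates
\begin{equation}\label{dens}
|E\cap B_t(x)|\ge c_0t^3,\quad |B_t(x)\setminus E|\ge c_0t^3,\quad c_0t^2\le\sigma(B_t(x))\le c_0^{-1}t^2
\end{equation}
for $x\in\Sigma$, $B_t(x)\Subset\Omega$ and $t\le t_*(M,\Lambda,\beta)$, with $c_0=c_0(M)>0$. We recall the proof in Section \ref{s8}. In particular $|\Sigma|=0$. After changing $E$ on a null set, we always assume that $\Omega$ is the disjoint union of $\Sigma$ and two open sets, $E$ and $E'$. Then $\Sigma=\partial E\cap\Omega$.
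\end{remark}

Our main result is the following.

\begin{theorem}\label{main}
Assume \eqref{H1} and \eqref{H2}, and let $E$ be an almost minimizer in $B_1\subset\R^3$. Then $\xi$ has a continuous representative on $\Sigma\cap B_{1/2}$, and
\begin{equation}\label{modulus}
|\xi(x)-\xi(y)|\le C\,\big|\log|x-y|\big|^{-1/8}
\end{equation}
for $x,y\in\Sigma\cap B_{1/2}$ with $0<|x-y|\le1/2$.

Moreover, for every $x_0\in\Sigma\cap B_{1/2}$, the set $E$ coincides in $B_{r_0}(x_0)$ with the epigraph, in the direction $\xi(x_0)$, of a function with Lipschitz constant at most $2M^2$. The constants $C$ and $r_0>0$ depend only on $M$, $\Lambda$ and $\beta$.
\end{theorem}

We call $\Phi$ \emph{strictly convex} if $\Phi(x,p+q)<\Phi(x,p)+\Phi(x,q)$ for linearly independent $p$ and $q$.

\begin{theorem}\label{C1}
Assume \eqref{H1} and \eqref{H2}, and let $\Phi$ be strictly convex. If $E$ is an almost minimizer in $\Omega\subset\R^3$, then $\partial E\cap\Omega$ is an embedded surface of class $C^1$.
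\end{theorem}

The third theorem says that every global minimizer is calibrated by a constant vector.

\begin{theorem}\label{global}
Let $\Phi=\Phi(p)$ satisfy \eqref{H1} and \eqref{H2}. A set $E$ with $\Sigma\ne\emptyset$ is a minimizer in $\R^3$ if and only if $\xi$ is $\sigma$-a.e.\ constant. In that case $E$ is the epigraph of a Lipschitz function on a plane, and it is a half-space if $\Phi$ is strictly convex.
\end{theorem}

\begin{remark}
Strict convexity is necessary in Theorem \ref{C1}, and all three theorems fail if the smoothness of $\Phi$ is simply omitted from Theorem \ref{main} and strict convexity is not assumed: the $\ell^1$ norm has a global minimizer which is not a manifold. See Section \ref{s7}. By \cite{Mo}, none of the theorems extends to $\R^4$. We do not know whether \eqref{H2} can be weakened to $\Phi\in C^1$, and we do not expect the exponent $1/8$ to be optimal.
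\end{remark}

\section{Applications}\label{s3}

\subsection{The $\ell^q$ perimeters}
For $2<q<\infty$ the $\ell^q$ norm is strictly convex and $C^2$ away from the origin, but its tangential Hessian degenerates on three great circles. Theorems \ref{C1} and \ref{global} give:

\begin{theorem}
Let $2<q<\infty$. Minimizers of the $\ell^q$ perimeter in open subsets of $\R^3$ have $C^1$ boundary, and the only nontrivial global minimizers are half-spaces.
\end{theorem}

\subsection{Crystals in a potential}
Equilibrium crystals minimize $P(E)+\int_EV$ at fixed volume. Each step of the scheme of Almgren, Taylor and Wang \cite{ATW} for anisotropic curvature flow minimizes an energy of the same form, with no constraint.

\begin{theorem}
Let $\Phi=\Phi(p)$ satisfy \eqref{H1} and \eqref{H2}, and let $V\in L^\infty_{loc}(\R^3)$. Suppose that $E$ minimizes $P(E)+\int_EV$ under compact perturbations, with or without a volume constraint. Then $\partial E$ is locally a Lipschitz graph and $\xi$ is continuous. If $\Phi$ is strictly convex, $\partial E$ is $C^1$.
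\end{theorem}

\begin{proof}
A perturbation in a ball of radius $r$ changes the volume and the potential term by $O(r^3)$. If there is a constraint, the volume can be restored elsewhere at a cost $O(r^3)$ by a volume-fixing variation, as in \cite[Example 21.3]{Ma}. So $E$ is an almost minimizer, with $\beta=1$, in a small ball around each point. We rescale and apply Theorems \ref{main} and \ref{C1}.
\end{proof}

\subsection{Nonconvex surface tensions}
Let $\Psi$ be positively homogeneous of degree one, and positive and locally $C^{1,1}$ in $\R^3\setminus\{0\}$. We do not assume that $\Psi$ is convex. Its convex envelope is
$$\Phi(p):=\inf\Big\{\sum\Psi(p_i):\ \sum p_i=p\Big\},$$
the infimum being over finite sums.

\begin{remark}\label{renv}
The envelope $\Phi$ satisfies \eqref{H1} and \eqref{H2}; compare \cite{KK}. Also, an almost minimizer for $\Psi$ is an almost minimizer for $\Phi$. Both facts are proved in Section \ref{s8}.
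\end{remark}

So Theorem \ref{main} covers every smooth surface tension:

\begin{theorem}
In $\R^3$, the boundary of an almost minimizer for $\Psi$, or for the relaxed integrand $\Phi$, is locally a Lipschitz graph on which $\nabla\Phi(\nu)$ is continuous.
\end{theorem}

In particular, singularities such as the cusps of \cite{TC} can occur in minimizing surfaces only if they are Lipschitz graphs or the surface tension fails to be $C^{1,1}$.

\section{Local perturbations}\label{s4}

In this section, in Section \ref{s5} and in Proposition \ref{key}, the integrand $\Phi$ does not depend on $x$. The set $E$ has finite perimeter in $B_1$, is normalized as in Remark \ref{rdens}, and satisfies \eqref{dens} for all $x\in\Sigma$ and $B_t(x)\subset B_1$. We also assume that, for some $\delta\ge0$,
\begin{equation}\label{delta}
P(E;B_1)\le P(F;B_1)+\delta\qquad\text{whenever }E\triangle F\Subset B_1 .
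\end{equation}
The constants $c$ and $C$ depend only on $M$.

For a vector measure $\mathbf m$ we write $\Phi(\mathbf m):=\Phi(d\mathbf m/d|\mathbf m|)\,|\mathbf m|$. This operation is subadditive. For $u\in BV_{loc}$ and Borel sets $A$ we have the coarea formula
\begin{equation}\label{coarea}
\Phi(Du)(A)=\int_\R P(\{u>\lambda\};A)\,d\lambda .
\end{equation}
The Wulff shape
$$W:=\{z:\ z\cdot p\le\Phi(p)\text{ for all }p\}$$
is a compact convex subset of $\overline B_M$. For $p\ne0$ we have $\nabla\Phi(p)\in W$ and $\nabla\Phi(p)\cdot p=\Phi(p)$.

The first lemma is the familiar duality between the smoothness of $\Phi$ and the uniform convexity of $W$. It will take the place of ellipticity. We fix $\kappa:=1/(32M)$.

\begin{lemma}\label{convex}
Let $|\nu|=1$ and $z\in W$. Then
\begin{equation}\label{gain}
\Phi(\nu)-z\cdot\nu\ge\frac1{4M}|\nabla\Phi(\nu)-z|^2 .
\end{equation}
Moreover, let $z_0,z_1\in W$ be distinct, and set
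\begin{equation}\label{taue}
\tau:=|z_0-z_1|,\qquad e:=(z_0-z_1)/\tau .
\end{equation}
Then
\begin{align}
|\nabla\Phi(\nu)-z_0|\le\kappa\tau^2\quad&\Longrightarrow\quad\nu\cdot e\ge\kappa\tau,\label{plus}\\
|\nabla\Phi(\nu)-z_1|\le\kappa\tau^2\quad&\Longrightarrow\quad\nu\cdot e\le-\kappa\tau.\label{minus}
\end{align}
\end{lemma}

\begin{proof}
Let $\zeta:=\nabla\Phi(\nu)$. By \eqref{H2},
$$z\cdot(\nu+w)\le\Phi(\nu)+\zeta\cdot w+M|w|^2,$$
and the choice $w=(z-\zeta)/(2M)$ gives \eqref{gain}.

Since $\tau\le2M$, we have $\kappa\tau\le1/16$. So $|\zeta-z_0|\le\kappa\tau^2$ implies $|\zeta-z_1|\ge\tau/2$. Then, by \eqref{gain},
$$\tau\,\nu\cdot e=(z_0-\zeta)\cdot\nu+\big(\Phi(\nu)-z_1\cdot\nu\big)\ge-\kappa\tau^2+\frac{\tau^2}{16M}=\kappa\tau^2 .$$
This is \eqref{plus}. Exchanging $z_0$ and $z_1$ we get \eqref{minus}.
\end{proof}

The second lemma shows that, if $\xi$ is close to $z_0$ on average, then $E$ is monotone in the direction $e$ at the corresponding scale.

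\begin{lemma}\label{cone}
There is $c_1=c_1(M)>0$ with the following property. Let $z_0$, $z_1$, $\tau$, $e$ be as in \eqref{taue}, let $x\in\Sigma$ and $B_t(x)\subset B_1$, and assume that
$$\int_{B_t(x)}|\xi-z_0|^2\,d\sigma\le c_1\tau^7t^2 .$$
Then, for all $s\in[t/8,t/2]$,
$$\overline B_{\kappa\tau s/8}(x+se)\subset E,\qquad \overline B_{\kappa\tau s/8}(x-se)\subset E'.$$
\end{lemma}

\begin{proof}
By scaling we take $x=0$ and $t=1$. Let $\lambda:=\kappa\tau s/8$, so that $c\tau\le\lambda\le1/256$. Suppose that $\overline B_\lambda(se)$ contains a point $y\notin E$. The ball $B_{\lambda/2}(y)$ either lies in $E'$ or meets $\Sigma$. In both cases, using \eqref{dens},
$$|B_{2\lambda}(se)\setminus E|\ge c\lambda^3,\qquad |E\cap B_\lambda|\ge c\lambda^3 .$$

Let $v\in B_{3\lambda}(se)$. By \eqref{plus}, $v\cdot\nu\ge\kappa\tau s-3\lambda>0$ wherever $|\xi-z_0|\le\kappa\tau^2$. We integrate $v\cdot D\chi_E$ along the segments $[a,a+v]$ with $a\in B_\lambda$, which lie in $B_1$. Since $|v|\le1$, Chebyshev's inequality gives
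\begin{align*}
\big|\{a\in E\cap B_\lambda:\ a+v\notin E\}\big|&\le\int_{B_1}(v\cdot\nu)^-\,d\sigma\\
&\le\sigma\big(B_1\cap\{|\xi-z_0|>\kappa\tau^2\}\big)\le Cc_1\tau^3 .
\end{align*}
Integrating over $v\in B_{3\lambda}(se)$ we find
$$c\lambda^6\le|E\cap B_\lambda|\,|B_{2\lambda}(se)\setminus E|\le Cc_1\tau^3\lambda^3 .$$
This is false if $c_1$ is small. For the second inclusion we exchange the roles of $E$ and $E'$ and replace $e$ by $-e$.
\end{proof}

The third lemma is a substitute for the maximum principle. Given a unit vector $e$, we use orthonormal coordinates $x=(x',x_3)$ with $x_3=x\cdot e$, and write $D_\rho:=\{|x'|<\rho\}\subset\R^2$.

\begin{lemma}\label{rearr}
Let $b,\rho_0>0$ be such that $\overline D_{\rho_0}\times[-b,b]\subset B_1$ and
$$\overline D_{\rho_0}\times\{b\}\subset E,\qquad\overline D_{\rho_0}\times\{-b\}\subset E'.$$
For almost every $\rho\in(0,\rho_0)$ the following holds, with $Q:=D_\rho\times(-b,b)$.

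Suppose that, for some $\ell>0$, each segment $\{y'\}\times[-b,b]$ with $|y'|=\rho$ contains a point $y$ such that its points with $x_3\ge y_3+\ell$ lie in $E$ and its points with $x_3\le y_3-\ell$ lie in $E'$. Then there is a Borel map $n:D_\rho\to S^2$ with $n\cdot e\ge0$ and
\begin{equation}\label{rearrest}
\int_Q\big|\xi(x)-\nabla\Phi(n(x'))\big|^2\,d\sigma\le C(\delta+\rho\,\ell).
\end{equation}
\end{lemma}

\begin{proof}
For $x'\in D_{\rho_0}$ let
$$g(x'):=b-\int_{-b}^b\chi_E(x',s)\,ds,\qquad F:=\{x_3>g(x')\}.$$
Since $E$ and $E'$ are open, $\sup|g|<b$ and $F$ agrees with $E$ near the two bases of the cylinder. Let $\pi(x):=x'$, and let $\mathbf m$ be the push-forward under $\pi$ of the restriction of $\nu\sigma$ to $D_{\rho_0}\times(-b,b)$. Integrating $D\chi_E$ in $x_3$ we see that $g\in BV(D_{\rho_0})$ and
$$\mathbf m=(-Dg,\mathcal L^2),$$
where $\mathcal L^2$ is the Lebesgue measure.

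The function $w:=x_3-g(x')$ has $Dw=\mathbf m\otimes dx_3$ and $\{w>\lambda\}=F+\lambda e$. By \eqref{coarea} on $D_\rho\times(0,1)$,
\begin{equation}\label{graph}
\Phi(\mathbf m)(D_\rho)=\int_\R P\big(F;D_\rho\times(-\lambda,1-\lambda)\big)\,d\lambda=P(F;Q).
\end{equation}

For almost every $\rho$, the perimeters of $E$ and $F$ do not charge $\partial Q$, and the traces of $\chi_E$ and $\chi_F$ on $\partial Q$ are their restrictions. For such $\rho$ we use $(F\cap Q)\cup(E\setminus Q)$ in \eqref{delta} and get
$$P(E;Q)\le P(F;Q)+\delta+M\,\HH\big((E\triangle F)\cap\partial Q\big).$$
On a lateral segment the hypothesis gives $|g(y')-y_3|\le\ell$. So $E\triangle F$ meets the segment in a set of length at most $2\ell$, and
\begin{equation}\label{compare}
P(E;Q)-P(F;Q)\le\delta+4\pi M\rho\,\ell .
\end{equation}

Let $\mu$ be the push-forward under $\pi$ of the restriction of $\sigma$ to $Q$. On $D_\rho$ we can write $\mathbf m=m\mu$ with $m$ Borel. As $\mathbf m\cdot e=\mathcal L^2$, we may take $m\cdot e\ge0$ everywhere. Let $n:=m/|m|$ where $m\ne0$, and $n:=e$ elsewhere. Then $\Phi(m)=\nabla\Phi(n)\cdot m$, and \eqref{graph} becomes
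$$P(F;Q)=\int_{D_\rho}\nabla\Phi(n)\cdot m\,d\mu=\int_Q\nabla\Phi(n(x'))\cdot\nu(x)\,d\sigma .$$
We insert this in \eqref{compare} and apply \eqref{gain} with $z=\nabla\Phi(n(x'))$. This gives \eqref{rearrest}.
\end{proof}

\section{Perturbations at large scales}\label{s5}

We keep the assumptions of Section \ref{s4}. From now on $r$ is small depending on $M$, and
\begin{equation}\label{scales}
\delta\le r^9,\qquad\eps:=\big(\log(1/r)\big)^{-1/2}.
\end{equation}
Note that $r\le\eps^2$. For $B_t(x)\subset B_1$ we define
$$\Theta(x,t):=t^{-2}\inf_{z\in\R^3}\int_{B_t(x)}|\xi-z|^2\,d\sigma .$$
If $x\in\Sigma$, the infimum is attained at
$$\xi_{x,t}:=\frac1{\sigma(B_t(x))}\int_{B_t(x)}\xi\,d\sigma\ \in W .$$

\begin{proposition}\label{transl}
For $r^4\le t\le2r$ we have
\begin{equation}\label{translest}
\int_{B_{2r}}\Theta(x,t)\,dx\le C\eps^2t^3 .
\end{equation}
\end{proposition}

\begin{proof}
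As in \cite{SV} we use a logarithmic cutoff: let $\psi\in C^\infty_c(B_{1/2})$ with $\psi=1$ in $B_{4r}$ and $|\nabla\psi(x)|\le C\eps^2/|x|$. By \eqref{dens}, $\sigma(B_s)\le Cs^2$ for $s\le1/2$; if $0\notin\Sigma$ this follows by covering $\Sigma\cap B_s$ with boundedly many balls of radius $s/2$ centered on $\Sigma$. Summing over the dyadic annuli between $4r$ and $1/2$ gives
\begin{equation}\label{cap}
\int|\nabla\psi|^2\,d\sigma\le C\eps^4\log(1/r)=C\eps^2 .
\end{equation}

For $h\in B_t$ let
$$T_h(x):=x+\psi(x)h,\qquad E_h:=T_h(E).$$
Since $|h||\nabla\psi|\le C\eps^2\le1/2$, the map $T_h$ is a diffeomorphism. The set $E_h$ coincides with $E$ outside $B_{1/2}$ and with $E+h$ in $B_{2r}$. From $DT_h=I+h\otimes\nabla\psi$ we compute
$$(\operatorname{cof}DT_h)\,\nu=\nu+w_h,\qquad w_h:=(h\cdot\nabla\psi)\,\nu-(h\cdot\nu)\,\nabla\psi ,$$
and the area formula gives
$$P(E_h;B_1)=\int_{B_1}\Phi(\nu+w_h)\,d\sigma .$$
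The vector $w_h$ is linear in $h$, so the first order term in \eqref{H2} disappears when we average over $h\in B_t$. Using \eqref{cap},
\begin{equation}\label{cost}
\frac1{|B_t|}\int_{B_t}P(E_h;B_1)\,dh\le P(E;B_1)+C\eps^2t^2 .
\end{equation}

Now let
$$u:=\frac1{|B_t|}\int_{B_t}\chi_{E_h}\,dh .$$
For $\lambda\in(0,1)$ the set $\{u>\lambda\}$ agrees with $E$ outside $B_{1/2}$. By \eqref{coarea} and \eqref{delta},
\begin{equation}\label{lower}
\Phi(Du)(B_1)\ge P(E;B_1)-\delta .
\end{equation}
By subadditivity, the measure
$$\mathcal D:=\frac1{|B_t|}\int_{B_t}\Phi(D\chi_{E_h})\,dh-\Phi(Du)$$
is nonnegative. Since $\delta\le r^9\le\eps^2t^2$, \eqref{cost} and \eqref{lower} give
\begin{equation}\label{defect}
\mathcal D(B_{2r})\le\mathcal D(B_1)\le C\eps^2t^2 .
\end{equation}

In $B_{2r}$ the sets $E_h$ are translates of $E$. There $\mathcal D$ is absolutely continuous, and its density at $x$ is
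$$\frac1{|B_t|}\bigg[\int_{B_t(x)}\Phi(\nu)\,d\sigma-\Phi\Big(\int_{B_t(x)}\nu\,d\sigma\Big)\bigg].$$
Choose $z\in W$ such that $z\cdot p=\Phi(p)$ for $p=\int_{B_t(x)}\nu\,d\sigma$. By \eqref{gain}, the bracket equals
$$\int_{B_t(x)}\big(\Phi(\nu)-z\cdot\nu\big)\,d\sigma\ge\frac{t^2}{4M}\,\Theta(x,t).$$
Together with \eqref{defect}, this proves \eqref{translest}.
\end{proof}

If $|x-y|<t$, then $\Theta(y,t)\le4\,\Theta(x,2t)$. Therefore
\begin{equation}\label{mean}
\Theta(y,t)\le Ct^{-3}\int_{B_t(y)}\Theta(x,2t)\,dx,
\end{equation}
and Proposition \ref{transl} implies
\begin{equation}\label{vmo}
\Theta(y,t)\le C\eps^2\qquad\text{for }y\in B_r,\quad r^4\le t\le r .
\end{equation}
These bounds cannot be summed over the scales $t$. On a well chosen cylinder they improve to summable ones.

\begin{lemma}\label{cyl}
Let $0\in\Sigma$, let $e$ be a unit vector, and let $0<\rho_0\le r$. Set $t_k:=2^{-k}r$. For $\rho$ in a subset of $(\rho_0/2,\rho_0)$ of positive measure, we have
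$$\int_{B_{t_k}(y)}|\xi-\xi_{0,r}|^2\,d\sigma\le C\,\frac r{\rho_0}\,\eps^2t_k^2$$
for all $y\in\Sigma\cap B_{r/2}$ with $|y'|=\rho$, and all $k\ge1$ with $t_k\ge r^4$.
\end{lemma}

\begin{proof}
Summing over the indices $k$ in the statement, let
$$S(\rho):=\sum_k2^{k/2}\,t_k^{-3}\int_{B_{2r}\cap\{||x'|-\rho|<t_k\}}\Theta(x,2t_k)\,dx .$$
By Fubini's theorem and \eqref{translest},
$$\int_0^\infty S(\rho)\,d\rho\le C\eps^2\sum_k2^{k/2}t_k\le C\eps^2r .$$
So $S(\rho)\le C\eta^2$, with $\eta^2:=\eps^2r/\rho_0$, on a subset of $(\rho_0/2,\rho_0)$ of positive measure. For such $\rho$ and for $y$ as in the statement, \eqref{mean} gives
$$\Theta(y,t_k)\le C2^{-k/2}\eta^2 .$$
By \eqref{dens} and \eqref{vmo},
$$|\xi_{y,t_1}-\xi_{0,r}|\le C\,\Theta(0,r)^{1/2}\le C\eta,$$
and likewise
$$|\xi_{y,t_{k+1}}-\xi_{y,t_k}|\le C\,\Theta(y,t_k)^{1/2}\le C2^{-k/4}\eta .$$
Hence $|\xi_{y,t_k}-\xi_{0,r}|\le C\eta$ for all these $k$. Combining this with the bound on $\Theta(y,t_k)$ we obtain the claim.
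\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{C1} and \ref{global}}\label{s6}

We first show that the average of $\xi$ changes little between the scales $r$ and $r^2$.

\begin{proposition}\label{key}
Under the assumptions of Section \ref{s4} and \eqref{scales}, if $0\in\Sigma$ and $r$ is small depending on $M$, then
$$|\xi_{0,r}-\xi_{0,r^2}|\le C\eps^{1/4}.$$
\end{proposition}

\begin{proof}
Let $z_0:=\xi_{0,r}$ and $z_1:=\xi_{0,r^2}$, and define $\tau$ and $e$ by \eqref{taue}. We assume that
\begin{equation}\label{absurd}
\tau\ge K\eps^{1/4},
\end{equation}
and reach a contradiction if $K\ge1$ is large depending on $M$.

\emph{The bases of the cylinder.} By \eqref{vmo}, \eqref{absurd} and $\tau\le2M$,
$$\int_{B_r}|\xi-z_0|^2\,d\sigma\le C\eps^2r^2\le c_1\tau^7r^2 .$$
Let
$$b:=r/8,\qquad\rho_0:=\kappa\tau r/64 .$$
Lemma \ref{cone}, with $x=0$, $t=r$ and $s=b$, gives $\overline D_{\rho_0}\times\{b\}\subset E$ and $\overline D_{\rho_0}\times\{-b\}\subset E'$.

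\emph{The lateral boundary.} We choose $\rho\in(\rho_0/2,\rho_0)$ for which both Lemma \ref{rearr} and Lemma \ref{cyl} apply, and set $Q:=D_\rho\times(-b,b)$. Then $\overline Q\subset B_{r/2}$. Also $B_{r^2}\subset Q$, because $\rho\ge c\eps^{1/4}r$ and $r$ is small.

Each segment $\{y'\}\times[-b,b]$ with $|y'|=\rho$ joins $E'$ to $E$, so it contains a point $y\in\Sigma$. By Lemma \ref{cyl} and \eqref{absurd}, for all $k\ge1$ with $t_k\ge r^4$,
$$\int_{B_{t_k}(y)}|\xi-z_0|^2\,d\sigma\le C\tau^{-1}\eps^2t_k^2\le c_1\tau^7t_k^2 .$$
The corresponding intervals $[t_k/8,t_k/2]$ cover $[r^4,2b]$. Thus Lemma \ref{cone} gives
$$y+se\in E,\qquad y-se\in E'\qquad\text{for all }s\in[r^4,2b].$$

\emph{The interior.} We can now use Lemma \ref{rearr} with $\ell=r^4$. The function $z(x):=\nabla\Phi(n(x'))$ satisfies
$$\int_Q|\xi-z|^2\,d\sigma\le C(r^9+r^5)\le Cr^5 .$$
Since $n\cdot e\ge0$, \eqref{minus} shows that $|z-z_1|>\kappa\tau^2$ everywhere. Taking norms in $L^2(B_{r^2},\sigma)$, and using \eqref{dens} and \eqref{vmo} at the scale $r^2$, we obtain
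$$c\,\tau^2r^2\le\|z-z_1\|\le\|z-\xi\|+\|\xi-z_1\|\le Cr^{5/2}+C\eps r^2\le C\eps r^2 .$$
So $\tau^2\le C\eps$, which contradicts \eqref{absurd} for large $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Constants may now depend on $M$, $\Lambda$ and $\beta$.

We begin with the dependence of $\Phi_p$ on $x$. Let $|\nu|=1$, $|w|\le1$ and $|x-y|\le1$. By convexity, \eqref{H1} and \eqref{H2},
\begin{align*}
\Phi_p(x,\nu)\cdot w&\le\Phi(x,\nu+w)-\Phi(x,\nu)\\
&\le\Phi_p(y,\nu)\cdot w+M|w|^2+3M|x-y|^\beta .
\end{align*}
Taking $|w|=|x-y|^{\beta/2}$ we find
\begin{equation}\label{holder}
|\Phi_p(x,\nu)-\Phi_p(y,\nu)|\le4M|x-y|^{\beta/2}.
\end{equation}

Fix $x\in\Sigma\cap B_{3/4}$, and let $P_x$ be the energy of the frozen integrand $\Phi(x,\cdot)$. Let $R$ be small and $E\triangle F\Subset B_R(x)$. If $P_x(F;B_R(x))\le P_x(E;B_R(x))$, then both sets have perimeter at most $CR^2$ in $B_R(x)$. So in all cases \eqref{H1} and Definition \ref{almost} give
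$$P_x(E;B_R(x))\le P_x(F;B_R(x))+CR^{2+\beta}.$$
Hence $(E-x)/R$ satisfies the assumptions of Section \ref{s4} for $\Phi(x,\cdot)$, with $\delta=CR^\beta$.

Given a small $s>0$, we set
$$\gamma:=\frac\beta{10+\beta},\qquad r:=s^\gamma,\qquad R:=s^{1-\gamma}.$$
Then $Rr=s$, $Rr^2=s^{1+\gamma}$ and $\delta=Cr^{10}\le r^9$. We apply \eqref{vmo} and Proposition \ref{key} and scale back. By \eqref{holder}, the field of the frozen integrand differs from $\xi$ by at most $Cs^{\beta/2}$ in $B_s(x)$. So the averages $\xi_{x,s}$ of the true field satisfy
\begin{align}
s^{-2}\int_{B_s(x)}|\xi-\xi_{x,s}|^2\,d\sigma&\le C|\log s|^{-1},\label{f1}\\
|\xi_{x,s}-\xi_{x,s^{1+\gamma}}|&\le C|\log s|^{-1/8}.\label{f2}
\end{align}
We use \eqref{f2} along the sequence $s^{(1+\gamma)^k}$, $k\ge0$. If $x$ is a Lebesgue point of $\xi$ with respect to $\sigma$, we get
\begin{equation}\label{f3}
|\xi(x)-\xi_{x,s}|\le C|\log s|^{-1/8}\sum_{k\ge0}(1+\gamma)^{-k/8}\le C|\log s|^{-1/8}.
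\end{equation}

Let $x,y\in\Sigma\cap B_{3/4}$ be Lebesgue points with $s:=|x-y|$ small. By \eqref{f1} and \eqref{dens},
$$|\xi_{y,s}-\xi_{x,2s}|\le C|\log s|^{-1/2}.$$
Together with \eqref{f3}, this gives \eqref{modulus} for $x$ and $y$. When $s$ is not small, \eqref{modulus} follows from $|\xi|\le M$. Lebesgue points are dense in $\Sigma$, so $\xi$ extends to $\Sigma\cap B_{3/4}$ with the same estimate.

Finally let $x_0\in\Sigma\cap B_{1/2}$. If $r_1$ is small, then for $\sigma$-a.e.\ $y\in B_{r_1}(x_0)$
$$\nu(y)\cdot\xi(x_0)\ge\Phi(y,\nu(y))-|\xi(y)-\xi(x_0)|\ge\frac1{2M}.$$
With $e:=\xi(x_0)/|\xi(x_0)|$ we deduce that $v\cdot D\chi_E\ge0$ in $B_{r_1}(x_0)$ whenever $|v-e|\le1/(2M^2)$. Let $\mathcal C$ be the interior of the cone generated by these vectors $v$. Every $y\in\Sigma$ is a limit of points of $E$ and of points of $E'$. Therefore, inside $B_{r_1}(x_0)$,
$$y+\mathcal C\subset E,\qquad y-\mathcal C\subset E'\qquad\text{for all }y\in\Sigma\cap B_{r_1}(x_0).$$
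It follows that, in a ball $B_{r_0}(x_0)$ with $r_0=c\,r_1$, the set $E$ is the epigraph of a $2M^2$-Lipschitz function in the direction $e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C1}]
By Theorem \ref{main}, applied in small balls, $\Sigma$ is locally a Lipschitz graph and $\xi$ is continuous. If $\Phi_p(x,\nu_1)=\Phi_p(x,\nu_2)=z$ for unit vectors $\nu_1$ and $\nu_2$, then
$$\Phi(x,\nu_1+\nu_2)\ge z\cdot(\nu_1+\nu_2)=\Phi(x,\nu_1)+\Phi(x,\nu_2).$$
This rules out $\nu_1=-\nu_2$, and strict convexity then forces $\nu_1=\nu_2$. So the continuous map $(x,\nu)\mapsto(x,\Phi_p(x,\nu))$ is injective on $\Omega\times S^2$, and it has a continuous inverse on compact sets. Hence $\nu$ has a continuous representative, and the graph is $C^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Let $E$ be a minimizer in $\R^3$. We apply \eqref{modulus} to $E/R$ and let $R\to\infty$. This shows that $\xi$ is a constant $z$. Then $\nu\cdot z=\Phi(\nu)\ge1/M$, and the last step in the proof of Theorem \ref{main} applies in all of $\R^3$. If $\Phi$ is strictly convex, $\nu$ is constant and $E$ is a half-space.

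Conversely, let $\xi\equiv z$ and $E\triangle F\Subset B$, where $B$ is a ball. Since $z\in W$ and $\chi_F-\chi_E$ has compact support in $B$,
$$P(F;B)\ge z\cdot D\chi_F(B)=z\cdot D\chi_E(B)=P(E;B).\qedhere$$
\end{proof}

\section{Two examples}\label{s7}

Suppose that $\Phi=\Phi(p)$ is not strictly convex. Then there are two linearly independent unit vectors with $\nabla\Phi(\nu_1)=\nabla\Phi(\nu_2)$. In the plane that they span, take a Lipschitz graph whose normal takes only the values $\nu_1$ and $\nu_2$, each on a subset of positive length of every arc. The cylinder over this curve bounds a global minimizer, by Theorem \ref{global}, and its normal is nowhere continuous. So Lipschitz regularity is the best possible conclusion in Theorem \ref{main}, and continuity holds for $\xi$ but not for $\nu$.

Next let $\Phi(p)=|p_1|+|p_2|+|p_3|$ and $E=\{x_1x_2>0\}$. Here
$$P(F;B)=\sum_{i=1}^3|D_i\chi_F|(B).$$
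The function $\chi_E$ is monotone on every line parallel to a coordinate axis, so no compact perturbation can decrease any of the three terms. Thus $E$ is a global minimizer, although $\partial E$ is not a manifold along the $x_3$-axis. Some smoothness of $\Phi$ is therefore needed in Theorem \ref{main}.

\section{Proofs of some remarks}\label{s8}

\begin{proof}[Proof of Remark \ref{rdens}]
The argument is standard; compare \cite{ANP}. Let $B_t(x)\Subset\Omega$. Comparing $E$ with $E\setminus B_s(x)$ we have, for almost every $s<t$,
\begin{equation}\label{cut}
\sigma(B_s(x))\le M^2\,\HH(E\cap\partial B_s(x))+M\Lambda t^{2+\beta}.
\end{equation}
This gives the upper bound in \eqref{dens}.

Let $\theta=\theta(M)>0$ be small, and suppose that $\Lambda t^\beta\le\theta$ and $|E\cap B_t(x)|\le\theta t^3$. We can choose $s\in(t/2,t)$ in \eqref{cut} with $\HH(E\cap\partial B_s(x))\le2\theta t^2$. The isoperimetric inequality for $E\cap B_s(x)$ then yields
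$$|E\cap B_{t/2}(x)|\le(C\theta)^{3/2}t^3\le\theta\,(t/2)^3 .$$
By iteration, $x$ is not a point of density one for $E$.

Now assume that $|E\cap B_t(x)|\le\theta(t/2)^3$. The previous step applies, with radius $t/2$, at every point of $B_{t/2}(x)$. Hence $|E\cap B_{t/2}(x)|=0$ and $x\notin\Sigma$. This proves the first inequality in \eqref{dens}, and the second is proved in the same way. The lower bound for $\sigma$ follows from the relative isoperimetric inequality.
\end{proof}

\begin{proof}[Proof of Remark \ref{renv}]
The bounds in \eqref{H1} pass from $\Psi$ to $\Phi$. By homogeneity,
$$\Psi(p+w)+\Psi(p-w)-2\Psi(p)\le C|w|^2/|p|\qquad\text{for }p\ne0,\ w\in\R^3 .$$
Let $|p|=1$ and $p=\sum p_i$ with $p_i\ne0$. Set $L:=\sum|p_i|\ge1$ and $w_i:=|p_i|\,w/L$. Then
\begin{align*}
\Phi(p+w)+\Phi(p-w)&\le\sum\big(\Psi(p_i+w_i)+\Psi(p_i-w_i)\big)\\
&\le2\sum\Psi(p_i)+C|w|^2/L .
\end{align*}
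Taking the infimum over the decompositions of $p$, we get
$$\Phi(p+w)+\Phi(p-w)-2\Phi(p)\le C|w|^2 .$$
For a subgradient $z$ of $\Phi$ at $p$ we have $\Phi(p-w)\ge\Phi(p)-z\cdot w$. Hence $\Phi(p+w)\le\Phi(p)+z\cdot w+C|w|^2$. So $\Phi$ is differentiable at $p$ and \eqref{H2} holds.

Now let $E$ be an almost minimizer for $\Psi$, and write $P_\Psi$ and $P_\Phi$ for the two energies. Let $E\triangle F\Subset B_{r'}\Subset B_r\Subset\Omega$, with concentric balls. By Jensen's inequality, the mollifications $v$ of $\chi_F$ at small scales satisfy $\int_{B_{r'}}\Phi(\nabla v)\le P_\Phi(F;B_r)$. We use the classical relaxation theorem \cite[Chapter X]{ET}: a Lipschitz function $v$ on a ball is a uniform limit of Lipschitz functions $v_j$ with $\int\Psi(\nabla v_j)\to\int\Phi(\nabla v)$. Choosing level sets by the coarea formula and taking a diagonal sequence, we find sets $F_j\to F$ in $L^1(B_{r'})$ with
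$$\limsup_jP_\Psi(F_j;B_{r'})\le P_\Phi(F;B_r).$$
Along a subsequence, for almost every $s<r'$ close to $r'$, we have $\HH((F_j\triangle E)\cap\partial B_s)\to0$. We compare $E$ with $(F_j\cap B_s)\cup(E\setminus B_s)$ and let $j\to\infty$. This gives
$$P_\Phi(E;B_s)\le P_\Psi(E;B_s)\le P_\Phi(F;B_r)+\Lambda r^{2+\beta}.$$
To conclude, let $s\to r'$ and then $r'\to r$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ATW} F. Almgren, J. E. Taylor and L. Wang, \emph{Curvature-driven flows: a variational approach}, SIAM J. Control Optim. 31 (1993).

\bibitem{ANP} L. Ambrosio, M. Novaga and E. Paolini, \emph{Some regularity results for minimal crystals}, ESAIM Control Optim. Calc. Var. 8 (2002).

\bibitem{B} E. Bombieri, \emph{Regularity theory for almost minimal currents}, Arch. Rational Mech. Anal. 78 (1982).

\bibitem{CSV} E. Cinti, J. Serra and E. Valdinoci, \emph{Quantitative flatness results and $BV$-estimates for stable nonlocal minimal surfaces}, J. Differential Geom. 112 (2019).

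\bibitem{CF} M. Colombo and A. Figalli, \emph{Regularity results for very degenerate elliptic equations}, J. Math. Pures Appl. 101 (2014).

\bibitem{DR} A. De Rosa, \emph{Lectures on existence and regularity of anisotropic minimal surfaces}, arXiv:2608.10275.

\bibitem{DS} D. De Silva and O. Savin, \emph{Minimizers of convex functionals arising in random surfaces}, Duke Math. J. 151 (2010).

\bibitem{ET} I. Ekeland and R. Temam, \emph{Convex analysis and variational problems}, North-Holland, 1976.

\bibitem{F} A. Figalli, \emph{Regularity of codimension-$1$ minimizing currents under minimal assumptions on the integrand}, J. Differential Geom. 106 (2017).

\bibitem{G} E. Giusti, \emph{Minimal surfaces and functions of bounded variation}, Birkh\"auser, 1984.

\bibitem{HC} D. W. Hoffman and J. W. Cahn, \emph{A vector thermodynamics for anisotropic surfaces I}, Surface Science 31 (1972).

\bibitem{KK} B. Kirchheim and J. Kristensen, \emph{Differentiability of convex envelopes}, C. R. Acad. Sci. Paris S\'er. I Math. 333 (2001).

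\bibitem{LL} T. Lacombe and X. Lamy, \emph{On $C^1$ regularity for degenerate elliptic equations in the plane}, arXiv:2407.00775.

\bibitem{LT} X. Lamy and R. Tione, \emph{Hyperbolic regularization effects for degenerate elliptic equations}, arXiv:2601.04753.

\bibitem{Ma} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem{Mo} F. Morgan, \emph{The cone over the Clifford torus in $\R^4$ is $\Phi$-minimizing}, Math. Ann. 289 (1991).

\bibitem{NP} M. Novaga and E. Paolini, \emph{Regularity results for some $1$-homogeneous functionals}, Nonlinear Anal. Real World Appl. 3 (2002).

\bibitem{SaV} F. Santambrogio and V. Vespri, \emph{Continuity in two dimensions for a very degenerate elliptic equation}, Nonlinear Anal. 73 (2010).

\bibitem{SV} O. Savin and E. Valdinoci, \emph{Some monotonicity results for minimizers in the calculus of variations}, J. Funct. Anal. 264 (2013).

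\bibitem{SSA} R. Schoen, L. Simon and F. J. Almgren, \emph{Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals}, Acta Math. 139 (1977).

\bibitem{T} J. E. Taylor, \emph{Crystalline variational problems}, Bull. Amer. Math. Soc. 84 (1978).

\bibitem{TC} J. E. Taylor and J. W. Cahn, \emph{A cusp singularity in surfaces that minimize an anisotropic surface energy}, Science 233 (1986).

\end{thebibliography}

\end{document}
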